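\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Per}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\El}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Xss}{X^{ss}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ent}{Ent}

\title[Weight of almost all Feynman graphs]{Logarithmic forms and the weight of almost all Feynman graphs}
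\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the Hodge type of the motivic period of almost every primitive graph in $\phi^4$ theory. At $\ell$ loops it is $(2\ell-3,\,t+8)$, where $t$ is the number of triangles in the completed graph. Hence almost no $\phi^4$ period is mixed Tate, and the non-Tate periods do not cancel in the sum over primitive graphs.
\end{abstract}
\maketitle

\section{Introduction}

Most of the periods of primitive $\phi^4$ graphs which have been computed, starting with \cite{BK}, are multiple zeta values. At $\ell$ loops their weight is $2\ell-3$, unless the graph has a weight drop. Brown and Yeats \cite{BY} explained most of the known drops combinatorially. Behind their work lies a question of Bloch, Esnault and Kreimer \cite{BEK}: what is the position of the Feynman integrand in the mixed Hodge structure of the graph?

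The position is described by a Hodge type $(p,q)$, and a multiple zeta value of weight $w$ has type $(w,w)$. In the cohomology of the complement of the graph hypersurface, the following answers are known:
\begin{center}
\begin{tabular}{ll}
wheels \cite{BEK} & $(2\ell-3,\,2\ell-3)$\\
denominator reducible graphs without weight drop \cite{BD} & $(2\ell-3,\,2\ell-3)$\\
the modular graph of \cite{K3}, with $\ell=8$ \cite{BD} & $(13,\,11)$
\end{tabular}
\end{center}
The last entry is not of Tate type. Point counts suggest that there are many such graphs \cite{BSmod,Sgeo}. Brown conjectured that the distance from Tate type is unbounded in $\phi^4$ theory, and that multiple zeta values of maximal weight become rare \cite{Brbig}. Panzer and Schnetz expect the proportion of multiple zeta values to tend to zero \cite{PS}. The results in the table, however, come from eliminating the variables one at a time, which is possible only for special graphs. The universality theorem of \cite{BB1} likewise says nothing about a typical graph.

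In this paper we answer the question for almost all graphs. Let $t$ be the number of triangles in the $4$-regular completion of $G$. Our main result, Theorem \ref{main}, is that for a proportion tending to $1$ of the primitive $\phi^4$ graphs $G$ with $\ell$ loops,
\[
\hbox{\emph{the motivic period of $G$ is of pure type }}\ (2\ell-3,\ t+8)\ .
\]
The number $t$ is asymptotically Poisson with mean $9/2$. So a typical graph has no drop in the Hodge filtration, but its Hodge-theoretic weight $2\ell+5+t$ is only about half of the weight $4\ell-6$ which multiple zeta values would suggest.

It follows that almost no $\phi^4$ period is mixed Tate, and that $p-q$ typically grows like $2\ell$. We also deduce that the contribution of the primitive graphs to the beta function is not mixed Tate at any sufficiently high loop order, and that the loop-graded half of the coaction conjecture of \cite{PS} fails.

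\begin{remark}
Our theorems are unconditional statements about motivic periods. To conclude that a real number is not a multiple zeta value one needs, as always, the period conjecture \cite{KZ}. We say so explicitly at the one place where it is used.
\end{remark}

\subsection{Outline}
In \S\ref{sectLog} we write the period as the integral of a form $\overline\omega$ on the space of $\ell+2$ points of a four-dimensional quadric modulo conformal transformations. For every graph, either $\overline\omega$ is logarithmic and its poles determine the Hodge type, or there is a weight drop. The problem is then to control all the singularities of the divisor where propagators vanish, on the semistable locus. Related varieties are known to have mild singularities when the dimension is large compared to the degree of the graph \cite{Kap}. In dimension four and degree four there is no room to spare.

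In \S\ref{sectInc} we estimate how often two points of the quadric can be almost null separated. The estimate is a form of the Strichartz inequality for the cone \cite{Str}. We describe its near-extremal sets by a greedy decomposition, as in the refined inequalities of \cite{MVV}, and show that they cannot be arranged along the edges of an expander.

In \S\ref{sectVol} we combine this with the method of counting colourings by entropy \cite{Bow,BSz}. The result is a volume estimate, at one fixed scale, which holds for almost all graphs.

In \S\ref{sectSing} a theorem of Guan \cite{Guan} converts the volume estimate into an estimate for spaces of arcs \cite{Mu,ELM}. It has a small error, which we remove by a deformation argument. (The idea of detecting singularities by the square of a Jacobian ideal occurs in \cite{CM}.) In \S\ref{sectMain} we return to periods.

\subsection{Background}
A $4$-regular graph $\Gamma$ is \emph{completed primitive} if its only cuts with at most four edges are those which isolate a vertex. The primitive $\phi^4$ graphs are the graphs $G=\Gamma\backslash v$ \cite{Sphi4}. We write $V$, $E$ for the vertices and edges of $\Gamma$, and $n=|V|=\ell+2$. The period of $G$ is
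\[
I_G=\int_{\alpha_e>0}\frac{\Omega_\alpha}{\Psi_G^2}\ ,\qquad \Psi_G=\sum_{T}\prod_{e\notin T}\alpha_e\ ,
\]
where $T$ runs over spanning trees and $\Omega_\alpha$ is the standard projective volume form.

A property holds for \emph{almost all} $\Gamma$ if the proportion of simple $4$-regular graphs on $\{1,\ldots,n\}$ which have it tends to $1$. The following hold for almost all $\Gamma$.
\begin{enumerate}
\item[(G1)] Apart from the simple eigenvalue $4$, the adjacency eigenvalues have modulus at most $3.6$ \cite{Fr}.
\item[(G2)] For given $\gamma>0$ and a suitable $\eps_\gamma>0$, every subgraph with $k\leq\eps_\gamma n$ vertices has at most $(1+\gamma)k$ edges.
\end{enumerate}
For (G2), the expected number of offending sets of $k$ vertices in the pairing model is at most $(C(k/n)^\gamma)^k$. Moreover the number of cycles of a fixed length $k$ is asymptotically Poisson with mean $3^k/2k$ \cite{Bol}. Almost all $\Gamma$ are completed primitive: use (G1) if both sides of a cut have more than $20$ vertices, and (G2) otherwise.

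\smallskip
We use the ring of motivic periods of \cite{Brnotes}, and denote its complexification by $\Per$. It is spanned by matrix coefficients $[\mathsf H,\sigma,\omega]$, where $\mathsf H$ is a mixed Hodge structure with a de Rham $\Q$-structure, $\sigma$ is a Betti covector, and $\omega$ is a de Rham vector. They are bilinear in $\sigma,\omega$ and compatible with morphisms, and the period map sends them to $\langle\sigma,\omega\rangle$. Deligne's splitting $\mathsf H_\C=\bigoplus I^{p,q}$ is functorial and respects tensor products. Applying it to $\omega$ gives a bigrading of rings
\[
\Per=\bigoplus_{p,q}\Per^{p,q}\ .
\]
Elements of $\Per^{p,q}$ are said to have \emph{type} $(p,q)$. Periods of mixed Tate motives over number fields lie in $\bigoplus_p\Per^{p,p}$. The graph motive of \cite{BEK} defines an element $I^\mm_G\in\Per$ with period $I_G>0$.

\smallskip
Finally we recall some birational geometry \cite{JM,ELM}. Take a complex function field of dimension $d$. A real valuation $v$ is \emph{quasi-monomial of rank $r$} if there are functions $y_1,\ldots,y_r$ with rationally independent values, and $y_{r+1},\ldots,y_d$ with value $0$ and algebraically independent residues. All our valuations are of this kind. The \emph{log discrepancy} of a form $\omega=f\,d\log y_1\wedge\ldots\wedge d\log y_d$ is $a(v)=v(f)$. It does not depend on the $y_i$, and it is unchanged by finite field extensions. For a divisor it is $1+\ord\omega$.

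\begin{definition}
Let $\omega$ be a non-zero rational top form on a smooth variety $X$. It is \emph{logarithmic} on $X$ if $a(v)\geq0$ for all $v$ with a centre on $X$. Its \emph{depth} is then the largest rank of such a $v$ with $a(v)=0$. The centres of the $v$ with $a(v)=0$ are the \emph{lc centres}.
\end{definition}

On a resolution where the divisor of $\omega$ has simple normal crossings, this means that the poles are simple, and the depth is the largest number of them which meet. We use the same words for a pair $(X,D)$, by choosing locally a form with divisor $-D$, and then say \emph{log canonical} for logarithmic. Put $A(v)=a(v)+v(D)$. An arc is a $\C[[z]]$-point. Our sets of arcs are always pulled back from some jet scheme, where components and codimensions are computed. We need three facts.
\begin{enumerate}
\item[(B1)] In a log canonical pair, an intersection of lc centres is a union of lc centres \cite{KK}.
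\item[(B2)] A monomial valuation $v$ with integer weights on a resolution is the generic order of vanishing on a closed irreducible set of arcs of codimension $A(v)$ \cite{ELM}.
\item[(B3)] Let $\fa_i$ be ideals and $c_i\geq0$. If $A(v)\geq\sum c_iv(\fa_i)$ for all $v$, then the arcs with $\ord\fa_i\geq m_i$ for all $i$ have codimension at least $\sum c_im_i$ \cite{Mu,ELM}.
\end{enumerate}

\section{Logarithmic forms and weight drop}\label{sectLog}

\subsection{Convergent integrals}
Let $\omega$ be a rational top form on a $d$-dimensional variety over $\Q$. Let $\sigma$ be a finite sum of oriented open $\Q$-semi-algebraic sets of real points, on which $\omega$ is absolutely integrable. A \emph{good model} is a smooth projective model $Y$ with a simple normal crossing divisor $P+B$ which contains the zeros and poles of $\omega$ and the boundaries of these sets, $P$ being the reduced polar divisor. Locally each set is a union of orthants and $\omega$ is a monomial times a unit. So convergence forces the closure of $\sigma$ to avoid $P$, as in \cite{BB2}, and we can define
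\[
\int^\mm_\sigma\omega=\big[H^d(Y\backslash P,B\backslash P),\sigma,\omega\big]\ .
\]

\begin{lemma}\label{change}
This is independent of the model, additive in $\sigma$, multiplicative, and invariant under changes of variables by algebraic functions. For the parametric integral it equals $I_G^\mm$.
\end{lemma}

\begin{proof}
More generally, a matrix coefficient is defined by any pair $(U,B)$, with $U$ smooth and $\dim B<d$, such that $\omega$ is regular on $U$ and $\sigma$ has compact closure and boundary in $B$. By functoriality it does not change if $B$ is enlarged. This gives additivity. The graph motive is such a pair.

Suppose that $(U_1,B_1)$ and $(U_2,B_2)$ are related by a change of variables, possibly the identity. After subdividing $\sigma$, the Zariski closure of its graph in $U_1\times U_2$ is irreducible. Let $U$ be a resolution of it. The two forms have the same pull-back to $U$. The lift of $\sigma$ has compact closure, since $U\to U_1\times U_2$ is proper. After enlarging the $B_i$ we get morphisms $(U,B)\to(U_i,B_i)$, which identify the three matrix coefficients. Multiplicativity is the K\"unneth formula.
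\end{proof}

\subsection{Points on a quadric}
Let $Q\subset\PP^5$ be the quadric $x_1^2+\ldots+x_4^2=x_0x_5$. Write $x\cdot y$ for its bilinear form and $\SO_6$ for its group. Then $Q$ compactifies $\mathbb A^4$, on which $x\cdot y$ is a constant times $(x-y)^2$. For a completed primitive graph $\Gamma$ with $n\geq6$ vertices put
\[
X=Q^V,\qquad q_e=x_u\cdot x_v\ \hbox{ for } e=uv,\qquad D_e=\{q_e=0\},\qquad D=\sum_{e\in E}D_e\ .
\]
Since $K_Q=\OO(-4)$ and $\Gamma$ is $4$-regular, there is an $\SO_6$-invariant rational top form $\omega$ on $X$ with divisor $-D$.

\begin{lemma}\label{stab}
Suppose that $x\in X$ has five linearly independent entries, each of which belongs to a triple of entries with non-zero pairwise products. Then $x$ has finite stabiliser. The points with infinite stabiliser have codimension at least $2$.
\end{lemma}

\begin{proof}
An element $\xi$ of the Lie algebra of the stabiliser satisfies $\xi x_v=\lambda_vx_v$ and $(\lambda_u+\lambda_v)\,x_u\cdot x_v=0$. So it kills each such triple. It is skew of rank at most $1$, hence zero. Thus for each $v$ the points with infinite stabiliser lie in a divisor whose equation does not involve $x_v$. No prime divisor lies in all of these.
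\end{proof}

Let $Y$ be a projective model of the field $\Q(X)^{\SO_6}$. It has dimension
\[
d=4n-15=4\ell-7\ .
\]
Contracting $\omega$ with a basis of the Lie algebra gives an invariant horizontal form. This is the pull-back of a rational top form $\overline\omega$ on $Y$.

\begin{prop}\label{position}
There is a chain $\sigma$, and a unit $u\in\Per$ of type $(4-2\ell,4-2\ell)$, such that $I_G^\mm=u\int^\mm_\sigma\overline\omega$.
\end{prop}

\begin{proof}
This is the usual passage to position space \cite{Sphi4}, carried out with Lemma \ref{change}. Place the deleted vertex at $\infty$ and one vertex of $G$ at $0$. The others form a vector $x\in\R^{4\ell}$. Normalise $q_e=(x_u-x_v)^2$, and consider the positive integral
\[
\int_{a_e>0}\ \int_{\PP^{4\ell-1}(\R)}\frac{\Omega_a\wedge\Omega_x}{\big(\sum_{e\in G}a_eq_e\big)^{2\ell}}\ .
\]
The substitution $b_e=a_eq_e$ writes it as the volume of a simplex times $J=\int\Omega_x/\prod_{e\in G}q_e$. On the other hand $\sum a_eq_e$ is the sum of four copies of the quadratic form of the reduced Laplacian, whose determinant is $\Psi_G(\alpha)/\prod\alpha_e$ for $\alpha_e=1/a_e$. Changing $x$ by the Cholesky factor of the Laplacian writes the integral as $I_G\int\Omega_y/(\sum y_i^2)^{2\ell}$. The last factor comes from $H^{4\ell-1}$ of the complement of a smooth quadric in $\PP^{4\ell-1}$, which has rank one. So it is a unit of type $(2\ell,2\ell)$.

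The pair $(0,\infty)$ has an open orbit in $Q^2$, with stabiliser $\mathbb G_m\times\SO_4$. Dividing $\omega$ by the invariant volume forms of this orbit and of $\mathbb G_m$ leaves the integrand of $J$, up to a rational factor. Dividing further by the Haar form of $\SO_4$ leaves $\overline\omega$. Let $\sigma$ be the set of real configurations for which the first three points form a triangular matrix with positive diagonal, the first being $(1,0,0,0)$. By Gram--Schmidt, $\SO_4(\R)\times\sigma$ covers $\PP^{4\ell-1}(\R)$ twice, up to sets of lower dimension. Hence $J^\mm$ is a rational multiple of $\int^\mm_\sigma\overline\omega$ times the motivic volume of $\SO_4(\R)$. The latter comes from $H^6(\SO_4)$ and is a unit of type $(4,4)$.
\end{proof}

\subsection{A criterion for weight drop}
The next statement holds for every graph. It should be compared with the results of \cite{BD} on denominator reduction.

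\begin{thm}\label{dichotomy}
Let $G$ be a primitive $\phi^4$ graph with $\ell\geq4$ loops. If $\overline\omega$ is logarithmic on $Y$, of depth $k$, then $I_G^\mm$ has type $(2\ell-3,\,k-2\ell+4)$. Otherwise all components of $I^\mm_G$ have $p,q\leq2\ell-4$.
\end{thm}

\begin{proof}
Take $Y$ to be a good model, and let $\mathsf H=H^d(Y\backslash P,B\backslash P)$. By \cite{De}, its Hodge types satisfy $p,q\leq d$, and $F^d\mathsf H=H^0(Y,K_Y+P)$. We claim that, for a suitable $Y$, this space consists of constant multiples of $\overline\omega$.

Let $\pi:X\dashrightarrow Y$ be the quotient map. By Lemma \ref{stab}, $\pi^*\overline\omega$ has order $-1$ along each $D_e$ and order $0$ along every other prime divisor $Z$ of $X$. Only finitely many $Z$ map into $P$, and each induces a divisorial valuation on $Y$. After blowing up $Y$ we may assume that each of them dominates a divisor. The new polar locus lies over the old one, so no further $Z$ appear. If $Z$ dominates a component of $P$, then $\pi^*\overline\omega$ has a pole along $Z$. Hence only the $D_e$ can map into $P$.

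Now let $f\overline\omega\in H^0(Y,K_Y+P)$. Its pull-back has at most logarithmic poles along the $D_e$ and no others. So $\pi^*f$ has no poles on $X$ and is constant, as claimed.

If $\overline\omega$ is not logarithmic then $F^d\mathsf H=0$, and $p,q\leq d-1$ by Hodge symmetry. If it is logarithmic then it spans $F^d\mathsf H$, so it lies in a single $I^{d,q}$. Its image in $H^d(Y\backslash P)$ has weight exactly $d+k$, because its residues on the $k$-fold intersections of $P$ are non-zero holomorphic forms. Thus $q=k$. Now apply Proposition \ref{position}.
\end{proof}

\section{Incidences on the quadric}\label{sectInc}

From now on we work over $\C$, in coordinates where $x\cdot y=\sum_1^6 x_iy_i$. In estimates, points of $Q$ are represented by unit vectors. Let $\nu$ be the probability measure on $Q$ which is invariant under the compact group $\SO_6(\R)$. We write $\lesssim$ for an inequality up to a constant factor.

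\subsection{Two estimates}
For $Z\subset Q\times Q$ put
\[
\K_s(Z)=e^s\,\nu^2\{(x,y)\in Z:|x\cdot y|^2\leq e^{-s}\}\ ,\qquad\K(Z)=\sup_{s\geq0}\K_s(Z)\ .
\]

\begin{lemma}\label{fourier}
For measurable $A,B\subset Q$ and $0\leq j\leq s$,
\[
\K_s(A\times B)\lesssim\K_j(A\times B)+(1+j)e^{-j}\big(\nu(A)\nu(B)\big)^{1/2}\ .
\]
\end{lemma}

\begin{proof}
After a fixed finite partition of $Q$ we may assume that $A$ and $B$ lie in a bounded part of one affine chart $\C^4$. There $|x\cdot y|$ is comparable to $|q(x-y)|$, where $q$ is the sum of four squares. Let $\chi\geq0$ be a smooth radial function on $\C$ with compact support, equal to $1$ on a large disc, and put
\[
\kappa_s(x)=e^s\chi\big(e^{s/2}q(x)\big)=\int_\C\widehat\chi(e^{-s/2}\alpha)\,e^{i\,\mathrm{Re}\,\alpha q(x)}\,d^2\alpha\ .
\]
Then $\K_s\lesssim\langle1_A,\kappa_s*1_B\rangle$ and $\langle1_A,\kappa_{j+C}*1_B\rangle\lesssim\K_j$, for a constant $C$. We may assume that $s\geq j+C$.

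Convolution with $e^{i\,\mathrm{Re}\,\alpha q}$ on $\R^8$ is a Fourier multiplier whose modulus is a constant times $|\alpha|^{-4}$. On a bounded set its $L^2$ operator norm is also $O(1)$. Since $\widehat\chi$ is smooth, bounded and even, $\kappa_s-\kappa_{j+C}$ has operator norm there
\[
\lesssim\int_\C\min(1,e^{-j}|\alpha|^2)\min(1,|\alpha|^{-4})\,d^2\alpha\lesssim(1+j)e^{-j}\ .\qedhere
\]
\end{proof}

Suppose that $\nu(A)\leq e^{-a}$ and $\nu(B)\leq e^{-b}$. Put $H=a+b$, and for $0\leq\beta\leq1/4$ let
\[
p_\beta=e^H\,\nu^2\{(x,y)\in A\times B:|x\cdot y|\leq e^{-H/8+\beta H/2}\}\leq1\ .
\]
Divide the range of $s$ at $H/4\pm\beta H$. We use trivial bounds in the first two ranges and Lemma \ref{fourier} in the third, and obtain
\begin{equation}\label{strichartz}
\K(A\times B)\lesssim(1+H)\,e^{-3H/4}\big(e^{-\beta H}+e^{\beta H}p_\beta\big)\ .
\end{equation}

The second estimate is a curvature condition of the kind studied in \cite{Ob}. For $T\in\mathrm{GL}_6(\C)$ let $\El(T)=\{x\in Q:|T^{-1}x|\leq1\}$.

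\begin{lemma}\label{ellipsoid}
We have $\nu(\El(T))\lesssim|\det T|^{4/3}$. If $y_1,\ldots,y_6$ are independent uniform points of a set $B$ of positive measure, then $|\det(y_1,\ldots,y_6)|\gtrsim\nu(B)^{3/4}$ with probability at least $1/14$.
\end{lemma}

\begin{proof}
The measure $\delta(x\cdot x)\,dx$ on the unit ball of $\C^6$ projects to a multiple of $\nu$. After a unitary change of coordinates, $Tw\cdot Tw=\sum s_iw_i^2$ with $s_i>0$ of geometric mean $s=|\det T|^{1/3}$. Hence
\begin{align*}
\nu(\El(T))&\lesssim|\det T|^2\int_{\C^6}e^{-|w|^2}\delta\Big(\sum s_iw_i^2\Big)dw\\
&\lesssim|\det T|^2\int_\C\prod_i(1+s_i^2|\alpha|^2)^{-1/2}\,d^2\alpha\ .
\end{align*}
By convexity the product is at most $(1+s^2|\alpha|^2)^{-3}$, whose integral is a constant times $s^{-2}$. This proves the first statement.

Among seven random points, choose six with the largest determinant. By Cramer's rule the remaining one is a combination of them with coefficients of modulus at most $1$. By symmetry, $y_7\in\El(\sqrt6\,(y_1,\ldots,y_6))$ with probability at least $1/7$. Given that the determinant is less than $c\,\nu(B)^{3/4}$, this event has probability $O(c^{4/3})$. Take $c$ small.
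\end{proof}

\subsection{Good pairs}
Let $h:Q\to\N$ be a measurable function whose level sets $A_a=\{h=a\}$ satisfy $\nu(A_a)\leq e^{-a}$. By \eqref{strichartz} with $\beta=0$,
\begin{equation}\label{allpairs}
\K(A_a\times A_b)\lesssim(1+H)e^{-3H/4}\ ,\qquad H=a+b\ .
\end{equation}
This can only be sharp on pairs of ellipsoids which are nearly dual to each other.

\begin{prop}\label{good}
Let $0<\eps\leq1/8$ and $\beta=\eps/200$. One can choose matrices $T_x$ and a symmetric set of \emph{good} pairs in $Q\times Q$, the others being \emph{bad}, such that for a good pair $(x,y)\in A_a\times A_b$:
\begin{enumerate}
\item $a,b\geq H/8\geq1/\eps$;
\item $x\in\El(T_x)$ and $1\leq\|T_x\|\leq2$;
\item the singular values of $T_x^\top T_y$ lie between $e^{-H/8\pm51\eps H}$.
\end{enumerate}
Moreover, with a constant depending only on $\eps$,
\begin{equation}\label{badpairs}
\K\big(\hbox{bad pairs in }A_a\times A_b\big)\lesssim(1+H)e^{-3H/4-\beta H}\ .
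\end{equation}
\end{prop}

\begin{proof}
Remove disjoint \emph{pieces} from $A_a$ for as long as possible. Here a piece is a set of measure at least $e^{-a-\eps a}$ which lies in some $\El(T)$ with
\[
\|T\|\leq2\ ,\qquad|\det T|\leq e^{-3a/4+\eps a}\ .
\]
There are at most $e^{\eps a}$ pieces. Call the remainder $A_a^0$, and put $T_x=T$ on each piece. Fix $H_0$ large in terms of $\eps$. We call a pair good if $H\geq H_0$, $\min(a,b)\geq H/8$, both points lie in pieces, and
\[
\|T_x^\top T_y\|\leq e^{-H/8+10\eps H}\ .
\]
Then (1) and (2) are clear. Lemma \ref{ellipsoid} gives $|\det T_x^\top T_y|\geq e^{-3H/4-\eps H}$, and (3) follows.

For $H<H_0$, \eqref{badpairs} follows from \eqref{allpairs}. By Lemma \ref{fourier} and homogeneity, $\nu\{x:|x\cdot y|^2\leq e^{-s}\}\lesssim e^{-s}$ for each $y$. So $\K(A_a\times A_b)\lesssim e^{-\max(a,b)}$, which settles the case $\min(a,b)<H/8$. Two kinds of bad pair remain.

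First consider $A^0_a\times A_b$. By \eqref{strichartz} it suffices to show that $p_\beta\leq e^{-2\beta H}$ for this product. Suppose not. Put $r=e^{-H/8+\beta H/2}$ and $B_x=\{y\in A_b:|x\cdot y|\leq r\}$. Then $\nu(B_x)\geq\frac12e^{-b-2\beta H}$ for a set of $x\in A_a^0$ of measure at least $\frac12e^{-a-2\beta H}$. By Lemma \ref{ellipsoid} and Fubini's theorem on $A_a^0\times A_b^6$, there is a matrix $N=(y_1,\ldots,y_6)$ such that
\begin{gather*}
|\det N|\gtrsim e^{-3b/4-3\beta H/2},\\
\nu\{x\in A_a^0:|x\cdot y_i|\leq r\hbox{ for all }i\}\gtrsim e^{-a-14\beta H}.
\end{gather*}
The last set lies in $\El(T)$ for $T=\sqrt6\,r\,(N^\top)^{-1}$, and $|\det T|\lesssim e^{-3a/4+9\beta H/2}$. As $x$ is a unit vector, we may replace each singular value $\lambda$ of $T$ by $\sqrt2\min(\lambda,1)$, so that $\|T\|\leq2$. Since $14\beta H\leq0.56\,\eps a$, we have found another piece. This is a contradiction. The set $A_a\times A_b^0$ is treated symmetrically.

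Next consider two pieces with matrices $T,T'$, such that $N=T^\top T'$ has $\|N\|>e^{-H/8+10\eps H}$. Write $x=T\xi$ and $y=T'\zeta$ with $|\xi|,|\zeta|\leq1$, and put $s=e^{-9\eps H/2}$. If $|x\cdot y|\leq e^{-H/8+\eps H}$ then $|\xi\cdot N\zeta|\leq s^2\|N\|$. So
\[
|N\zeta|\leq s\|N\|\qquad\hbox{or}\qquad|\xi\cdot N\zeta|\leq s|N\zeta|\ .
\]
The first condition confines $y$ to an ellipsoid of determinant $\lesssim s|\det T'|$. For any other $y$, the second confines $x$ to one of determinant $\lesssim s|\det T|$. By Lemma \ref{ellipsoid},
\[
p_{2\eps}\lesssim e^H\big(s\,|\det T|\,|\det T'|\big)^{4/3}\leq e^{-4\eps H}\ .
\]
So this pair of pieces contributes $\lesssim(1+H)e^{-3H/4-2\eps H}$, by \eqref{strichartz}. There are at most $e^{\eps H}$ pairs of pieces.
\end{proof}

\subsection{Expanders}
Define the \emph{spread} of $x\in X$ to be $n^{-2}\sum_{u,v\in V}|x_u\cdot x_v|^2$. Write $h_v=h(x_v)$, and call an edge $uv$ good or bad according to the pair $(x_u,x_v)$.

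\begin{prop}\label{expander}
There is an absolute constant $\eps>0$ with the following property. If $\Gamma$ satisfies {\rm(G1)} and $x$ has spread at least $1/10$, then
\[
\EE_{uv}\big[(h_u+h_v)1_{uv\ \mathrm{bad}}\big]\geq\eps\,\EE_v[h_v]\ ,
\]
where the averages are over edges and over vertices.
\end{prop}

\begin{proof}
Suppose not, and put $\bar h=\EE_v[h_v]>0$. Let $v_0,v_1,\ldots$ be the stationary random walk on $\Gamma$, and abbreviate the subscript $v_i$ to $i$. If the first two edges are good, then the identity
\[
T_2=T_0\,(T_1^\top T_0)^{-1}(T_1^\top T_2)\ ,
\]
its mirror image, and Proposition \ref{good} give $|h_0-h_2|=O(\eps)h_1$. If the first edge is bad and the second is good, then $h_0+h_2\leq7(h_0+h_1)$. The other cases are similar, so $\EE|h_0-h_2|=O(\eps)\bar h$.

Now $(\sqrt{h_0}-\sqrt{h_2})^2\leq|h_0-h_2|$, and the two-step walk has a spectral gap by (G1). So $\sqrt{h_v}$ has variance $O(\eps)\bar h$, and $h_v\geq\bar h/2$ for all but a proportion $O(\eps)$ of the vertices. By our assumption, the proportion of bad edges is then $O(\eps)$.

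Thus the first $41$ edges of the walk are good with probability $1-O(\eps)$. In that case
\[
T_0^\top T_{41}=(T_0^\top T_1)(T_2^\top T_1)^{-1}(T_2^\top T_3)\cdots(T_{40}^\top T_{41})
\]
has norm at most $\exp(-(h_0+h_{41})/8+O(\eps)h_0)$. For small $\eps$ this gives $|x_0\cdot x_{41}|\leq e^{-1/(16\eps)}$. Therefore $\EE|x_0\cdot x_{41}|^2=O(\eps)$.

But $|x\cdot y|^2$ is the Hilbert--Schmidt inner product of the unit matrices $\overline{xx^*}$ and $yy^*$. By (G1), its average over the ends of the walk differs from the spread by at most $0.9^{41}<1/20$. This is a contradiction for small $\eps$.
\end{proof}

We fix this $\eps$, and the corresponding $\beta$.

\section{Volumes}\label{sectVol}

\subsection{Stars}
\begin{definition}
For an edge $e$ let $\fa_e=(q_e)$. For a vertex $u$, with neighbours denoted $1,\ldots,4$, let $\fa_u$ be the ideal generated by the $5\times5$ minors of $(x_u,x_1,\ldots,x_4)$, each multiplied by $\prod_{1\leq i<j\leq4}x_i\cdot x_j$. For $i\in E\sqcup V$ let $|\fa_i|^2\leq1$ be the sum of the squared moduli of these generators. For a function $m$ on $E\sqcup V$ and a subset $S$ put $|m|_S=\sum_{i\in S}m_i$.
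\end{definition}

These ideals are invariant under $\SO_6$. The ideal $\fa_u$ vanishes where the star of $u$ degenerates.

\begin{lemma}\label{star}
There is $c_0\in(0,1]$ such that, on the space $Q^5$ of a single star with centre $u$:
\begin{enumerate}
\item $\big(|\fa_u|^{2c_0}\prod_{e\ni u}|q_e|^2\big)^{\theta-1}$ is integrable for every $\theta>0$;
\item the arcs with $\ord q_e\geq m_e$ for $e\ni u$, and $\ord\fa_u\geq m_u$, have codimension at least $\sum_{e\ni u}m_e+c_0m_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may fix $x_u$. The divisor $x_u\cdot x=0$ in $Q$ is a cone over a smooth quadric surface. It is resolved by blowing up its vertex, and the exceptional divisor has log discrepancy $2$. So $(Q^5,\sum D_e)$ is log canonical, and its lc centres are the intersections of the $D_e$. None of them lies in the zero set of $\fa_u$. Indeed, four general points of the cone have non-zero products, and together with $x_u$ they span $x_u^\perp$.

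On a resolution of $\fa_u$ and $\sum D_e$ we can therefore choose $c_0$ with $a(v)\geq c_0v(\fa_u)$ for each of the finitely many divisors involved, and hence for all $v$. This gives (1) by a change of variables, and (2) by (B3).
\end{proof}

\subsection{Counting colourings}
Given a colouring of $V$, let $\pi_\star$ be the law of the colours of a uniform vertex and its four neighbours in random order. Let $\pi_2$ and $\pi_1$ be its marginals on an edge and on a vertex. The following lemma is known \cite{Bow,BSz}. We recall the proof.

\begin{lemma}\label{count}
Fix a finite set of colours. For almost all $\Gamma$, the number of colourings with any given $\pi_\star$ is at most $n^{O(1)}\exp n\big(\Ent\pi_\star-2\Ent\pi_2\big)$, where $\Ent$ is Shannon entropy.
\end{lemma}

\begin{proof}
Use the pairing model \cite{Bol}, in which the graph is simple with probability bounded below. Assign to each vertex its colour and the colours which its four half-edges are to meet. By concavity of entropy, there are at most $n^{O(1)}e^{n\Ent\pi_\star}$ assignments which give $\pi_\star$. By Stirling's formula, a random pairing of the $4n$ half-edges respects a given assignment with probability at most $n^{O(1)}e^{-2n\Ent\pi_2}$. There are only $n^{O(1)}$ possible $\pi_\star$, so Markov's inequality applies.
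\end{proof}

\begin{prop}\label{volume}
There is an absolute constant $c>0$ with the following property. Let $\theta>0$, and fix $L$ sufficiently large in terms of $\theta$. Then for almost all $\Gamma$, and all $m:E\sqcup V\to[0,L]$,
\begin{multline*}
\nu^n\big\{x\hbox{ of spread}\geq1/8:\ |\fa_i|^2\leq e^{-m_i}\hbox{ for all }i\big\}\\
\leq\exp\big(-|m|_E-c\,|m|_V+\theta Ln\big)\ .
\end{multline*}
\end{prop}

\begin{proof}
Partition $Q$ into cells of diameter at most $e^{-L}$ and measure at least $e^{-O(L)}$. A point $x$ of our set colours each vertex $v$ by the cell containing $x_v$. Choose $y_v$ in that cell according to $\nu$, independently for each $v$. Then $y$ has spread at least $1/10$, and $|\fa_i(y)|^2\lesssim e^{-m_i}$.

Consider the laws of $y$ on a random vertex, directed edge, and ordered star. Let $\Delta_1,\Delta_2,\Delta_\star$ be their relative entropies with respect to $\nu,\nu^2,\nu^5$. These depend only on $\pi_\star$, and
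\[
\Delta_\star-2\Delta_2=-\Ent\pi_\star+2\Ent\pi_2-\sum_{\mathrm{cells}\ C}\pi_1(C)\log\nu(C)\ .
\]
By Lemma \ref{count}, the points with this $\pi_\star$ have measure at most $n^{O(1)}e^{-n(\Delta_\star-2\Delta_2)}$. Put $\mu=|m|_E/2n$ and $\mu'=|m|_V/n$. It suffices to prove that
\begin{equation}\label{goal}
\Xi:=\Delta_\star-2\Delta_2-2\mu\ \geq\ c\mu'-o(L)\ ,
\end{equation}
where $o(L)$ refers to $L\to\infty$ and is uniform in everything else.

Put $\delta=\Delta_2-\frac32\Delta_1-\mu$. Relative entropy with respect to a product measure is superadditive. Conditioning on the centre of the star therefore gives $\Delta_\star-\Delta_1\geq4(\Delta_2-\Delta_1)$, that is,
\begin{equation}\label{ent1}
\Xi\geq2\delta\ .
\end{equation}

Next we use Gibbs' inequality $\EE\log w\leq\Delta+\log\int w$. Let $f$ be the density of the vertex law, and $h=\max(0,\lfloor\log f\rfloor)$. Then $\nu\{h=a\}\leq e^{-a}$, $h=O(L)$, and $\EE h\geq\Delta_1-1$. Define good pairs for this $h$. With $H=h(x)+h(y)$, take
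\[
w(x,y)=\min\big(e^L,|x\cdot y|^{-2}\big)\exp\big(\tfrac34H+\beta H1_{\mathrm{bad}}\big)\ .
\]
The integral of the first factor over any set $Z$ is at most $(1+L)\K(Z)$. So $\int w\leq L^{O(1)}$ by \eqref{allpairs} and \eqref{badpairs}. Proposition \ref{expander} applies to every choice of the $y_v$, and gives $\EE\log w\geq\mu+(\frac32+\beta\eps)\EE h-O(1)$. Hence
\begin{equation}\label{ent2}
\delta\geq\beta\eps\Delta_1-o(L)\ .
\end{equation}

Finally, Gibbs' inequality for the functions of Lemma \ref{star}(1) gives $\Delta_\star\geq4\mu+c_0\mu'-o(L)$. Combining this with \eqref{ent1} and \eqref{ent2},
\[
c_0\mu'\leq\Xi+2\delta+3\Delta_1+o(L)\leq\Big(2+\frac3{2\beta\eps}\Big)\Xi+o(L)\ .
\]
This is \eqref{goal}.
\end{proof}

\section{Singularities}\label{sectSing}

Let $\Xss\subset X$ be the semistable locus for $\SO_6$ and $\OO(1,\ldots,1)$. For $m:E\sqcup V\to\N$, let $Z(m)$ be the set of arcs on $\Xss$ such that $\ord\fa_i\geq m_i$ for all $i$.

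\subsection{From volumes to arcs}
Call $x$ \emph{balanced} if the Hermitian matrix $n^{-1}\sum_vx_vx_v^*$ is real. This says that the moment map vanishes. So every non-empty closed invariant subset of $\Xss$ contains a balanced point \cite{KN}. The spread of a balanced point is the trace of the square of this matrix, and is therefore at least $1/6$.

We use the following case of a theorem of Guan \cite[Theorem 1.2]{Guan}. Let $U$ be a product of balls centred at $0$, and $\varphi<0$ a plurisubharmonic function on $U$ such that $e^{-\varphi}$ is not integrable near $0$. Then
\begin{equation}\label{guan}
\mathrm{vol}\{\varphi<-s\}\geq e^{-s}\,\mathrm{vol}(U)\qquad\hbox{for all }s>0\ .
\end{equation}
(The constant in \cite{Guan} is the reciprocal of the Bergman kernel at $0$, which here is $\mathrm{vol}(U)$.) It is essential for us that nothing is lost as the dimension grows.

\begin{prop}\label{bulk}
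Let $\Lambda,\eta>0$. For almost all $\Gamma$, all $M>0$, and all $m$ whose values are at most $\Lambda M/n$,
\[
\codim Z(m)\geq|m|_E+c\,|m|_V-\eta M\ .
\]
\end{prop}

\begin{proof}
We may assume that $m\neq0$ and that $b=\codim Z(m)$ is finite. Let $N$ be a common multiple of the non-zero $m_i$, and $\fa=\sum_{m_i>0}\fa_i^{N/m_i}$. Then $Z(m)$ is defined by $\ord\fa\geq N$. By (B3), the log canonical threshold of $\fa$ is at most $b/N$ somewhere on $\Xss$. The set where this happens is closed and invariant, so it contains a balanced point $x^0$.

Fix a small coordinate ball in $Q$, with a holomorphic lift to vectors of norm in $[\frac12,1)$. Move it to each $x_v^0$ by an element of $\SO_6(\R)$, and let $U$ be the product. The radius can be chosen, independently of $n$, so that all points of $U$ have spread at least $1/8$. Evaluated on the lifts,
\[
\varphi=\max_{m_i>0}\ m_i^{-1}\log|\fa_i|^2
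\]
is negative and plurisubharmonic, and $e^{-b\varphi}$ is not integrable near $x^0$. By \eqref{guan}, $\nu^n\{\varphi<-s\}\geq e^{-bs-O(n)}$.

Take $s=Ln/(\Lambda M)$. On this set $|\fa_i|^2\leq e^{C-sm_i}$ for unit vectors, with $C$ absolute. Proposition \ref{volume}, for the weights $\max(sm_i-C,0)\leq L$, gives
\[
bs\geq s\big(|m|_E+c\,|m|_V\big)-\theta Ln-O(n)\ .
\]
After dividing by $s$ the error is $(\theta+O(1/L))\Lambda M$. Choose $\theta$ small and then $L$ large.
\end{proof}

\subsection{Short cycles}
To deal with weights concentrated on few vertices, we need to understand a single cycle.

\begin{lemma}\label{cycle}
Let $D_1,\ldots,D_k\subset Q^k$ be the divisors of the edges of a cycle of length $k\geq3$. The pair $(Q^k,\sum D_i)$ is log canonical. Its depth is $k$ if $k\geq4$, and $4$ if $k=3$. The depth is attained by a valuation with centre $W_k$, where $W_k=\bigcap D_i$ if $k\geq4$, and $W_3$ is the set of triples lying on a line contained in $Q$.
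\end{lemma}

\begin{proof}
Any finitely many points of $Q$ lie in one affine chart. Choose coordinates $(a,b)\in\C^2\times\C^2$ there, such that $q_i=y_i\cdot(b_i-b_{i-1})$ with $y_i=a_i-a_{i-1}$. Let $\OO=\C[[z]]$, and let $Z$ be the set of jets, of some high order, with $\ord q_i\geq m_i$.

For fixed $a$ these are $\sum m_i$ linear conditions on $b$. The linear relations among them are the $\alpha\in\bigoplus_iz^{-m_i}\OO/\OO$ such that $p=\alpha_iy_i\bmod\OO^2$ is independent of $i$. Stratifying by the dimension of the space of relations, we find that
\[
\sum m_i-\codim Z=\dim\{(a,\alpha)\}-\dim\{a\}\ ,
\]
and that $Z$ and $\{(a,\alpha)\}$ have the same number of components of top dimension.

Fix the pole orders $j_i\geq0$ of the $\alpha_i$, and suppose that $j=j_k$ is the least. Then $\alpha$ has $\sum j_i$ parameters and $p$ has $2j$. For $i<k$ the equation $\alpha_iy_i=p$ imposes $2j_i$ conditions on $y_i$. Since $\sum y_i=0$, the last equation becomes $up=0$, where $u=\sum_i\alpha_k/\alpha_i\in\OO/z^j$. If $u$ has order $s\leq j$, this imposes $s+2(j-s)\geq j$ conditions. So this part of $\{(a,\alpha)\}$ has dimension at most
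\[
\dim\{a\}+3j-\sum j_i\ \leq\ \dim\{a\}\ .
\]
Equality requires either that all $j_i=0$, or that $k=3$, all $j_i=j$ and $u=0$. Each of these loci is irreducible, as $u=0$ is linear in the $1/\alpha_i$. Hence $\codim Z\geq\sum m_i$. The number of components where equality holds is at most $1$ if $k\geq4$, and at most $1+\min m_i$ if $k=3$.

By (B2) the pair is log canonical. If its depth is $r$, then (B2) gives $\gtrsim M^r$ distinct such components with all $m_i\leq M$. This proves the upper bound on the depth.

For $k\geq4$, the case $m_i=1$ shows that $W_k$ is irreducible and that there are no relations at its general point. So the $D_i$ meet transversally there. For $k=3$, put one point at the origin and view the other two as $2\times2$ matrices, so that $q$ is the determinant. Where $q_1=q_2=0$ they are $\lambda\otimes\mu$ and $\lambda'\otimes\mu'$, and $q_3=-(\lambda\wedge\lambda')(\mu\wedge\mu')$. So at a general point, $W_3$ is cut out by local coordinates $q_1,q_2,f,g$ with $q_3\equiv fg\bmod(q_1,q_2)$. Every monomial valuation with $v(q_1),v(q_2)>v(fg)$ has $a(v)=0$.
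\end{proof}

Fix an integer $R\geq5$. Let $\Theta\subset\Gamma$ be the union of the cycles of length at most $R$, and let $V',E'$ be the vertices and edges not in $\Theta$. We use (G2) with $\gamma=R^{-2}$. For almost all $\Gamma$ these cycles have $o(n)$ vertices in total, have no chords, and lie at distance more than $10$ from each other. In particular each edge of $E'$ has an end in $V'$. Put $c_1=\min(c,c_0/5)$.

\begin{prop}\label{allweights}
Let $\eta>0$ and $R\geq8/\eta$. For almost all $\Gamma$, and all $m$ which vanish on the vertices of $\Theta$,
\[
\codim Z(m)\geq|m|_E+c_1|m|_V-3\eta M\ ,\qquad\hbox{where }M=|m|_{E'}+|m|_V\ .
\]
\end{prop}

\begin{proof}
If $M=0$, use Lemma \ref{cycle}. Otherwise, call $m_i$ the weight of the condition $\ord\fa_i\geq m_i$, and call the vertices occurring in it its support. Let $S_0$ consist of the vertices of $\Theta$ and the supports of all conditions in $E'\sqcup V'$ of weight more than $\Lambda M/n$. Then $|S_0|\leq5n/\Lambda+o(n)$.

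Let $S_j$ be the set of vertices within distance $j$ of $S_0$. A support meets both $S_j$ and its complement for at most two values of $j$. So for some $S=S_j$ with $j\leq2/\eta$, the conditions which do this have total weight at most $\eta M$. Discard them. Choose $\Lambda$ so large that $|S|\leq\eps_\gamma n$.

The remaining conditions are supported either outside $S$ or inside $S$. The two groups involve disjoint variables, so their codimensions add. Proposition \ref{bulk} applies to the first group, with a loss of $\eta M$.

For the second group, take the subgraph induced on $S$ and contract the cycles of $\Theta$. We claim that any set $F$ of edges of the resulting graph has at most $2|F|/R$ independent cycles. We may assume that $F$ is connected and contains a cycle, so that it has at most $|F|$ vertices. If it meets no contracted cycle, then $|F|>R$, and (G2) gives at most $\gamma|F|+1$ independent cycles. Otherwise restore the contracted cycles which it meets. The result has at most $R|F|$ vertices, hence at most $\gamma R|F|+1$ independent cycles, and at least one is lost on contraction. This proves the claim.

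Give each edge the total weight of the remaining conditions which involve it, as an edge or as part of a star. These weights sum to at most $4M$. Choose a spanning forest greedily, in order of decreasing weight. For each $s$, the claim shows that it omits at most a proportion $2/R$ of the edges of weight more than $s$. So the omitted edges have weight at most $8M/R\leq\eta M$. Discard the conditions which involve them. The edges which are left contain no cycles except those of $\Theta$.

Since $\Gamma$ is $5$-colourable, we can keep a set of star conditions with pairwise non-adjacent centres and at least a fifth of the remaining star weight. These stars, the cycles of $\Theta$, and the other remaining edges are edge-disjoint. They can be ordered so that each meets the union of the earlier ones in at most one vertex. The jets of $\SO_6$ act transitively on the jets of $Q$ and preserve all the conditions. So the codimensions of these blocks add, and Lemmas \ref{star} and \ref{cycle} finish the proof.
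\end{proof}

\subsection{Removing the error}
Fix $\eta=c_1/100$ and $R\geq8/\eta$, and let $\Gamma$ have all the properties above. Let $\Sigma\subset\Xss$ be the union of the zero sets of the $\fa_w$, for $w\in V'$.

\begin{prop}\label{offsigma}
Every valuation whose centre lies in $\Sigma$ has $a(v)>0$ for the pair $(\Xss,D)$.
\end{prop}

\begin{proof}
Suppose not. As $a$ is rational and linear on each cone of monomial valuations on a resolution, there is a counterexample with integer weights. By (B2), there are then $w\in V'$ and $m$ such that
\[
m_w=1,\qquad m_u=0\ \hbox{ for vertices }u\neq w,\qquad\codim Z(m)\leq|m|_E\ .
\]
Choose $|m|_E$ minimal, and let $C$ be a component of $Z(m)$ of least codimension. For $u\in V'$ let $j_u$ be the generic order of $\fa_u$ on $C$. Note that $j_w\geq1$.

Let $e$ be an edge with an end $u\in V'$. We claim that $m_e\leq2j_u$, unless $m_e=1$ and $u$ is a neighbour of $w$. Suppose that $m_e>2j$, where $j=j_u$, and put $k=m_e-1-j\geq j$. Take a general arc of $C$, lift it to vectors $x_v\in\C[[z]]^6$, and number the neighbours of $u$ so that $e=u1$. By Cramer's rule there are $a,b\in\C[[z]]^6$ whose products with $(x_u,x_1,\ldots,x_4)$ are $(0,z^j,0,0,0)$ and $(z^j,0,0,0,0)$ respectively. Replace $x_u$ by
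\[
x_u+z^k(sa+\lambda b)\ ,\qquad\hbox{where}\quad2\lambda+z^{k-j}(sa+\lambda b)^2=0\ .
\]
The equation says that the new vector is isotropic, and Hensel's lemma gives a solution $\lambda\in s\,\C[[z,s]]$. This deformation adds $sz^{m_e-1}$ to $q_e$ and fixes every other $q_{e'}$.

If $k\geq1$, the deformation is trivial at $z=0$. If $k=0$, then $m_e=1$ and $j_u=0$, so $u\neq w$. Outside the exceptional case it therefore preserves the condition $\ord\fa_w\geq1$. Let $m^-$ be obtained by lowering $m_e$ by one. We have shown that $C$ lies in the closure of $Z(m^-)\backslash Z(m)$. Hence $\codim Z(m^-)\leq|m^-|_E$, contrary to minimality. This proves the claim.

Now let $m'$ agree with $m$ on edges, and put $m'_u=j_u$ for $u\in V'$ and $m'_u=0$ otherwise. Then $C\subset Z(m')$ and $|m'|_V\geq1$. By the claim,
\[
|m'|_{E'}+|m'|_V\leq9|m'|_V+16\leq25|m'|_V\ .
\]
Proposition \ref{allweights} gives $\codim C\geq|m|_E+(c_1-75\eta)|m'|_V>|m|_E$, a contradiction.
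\end{proof}

\begin{thm}\label{lc}
For almost all $\Gamma$, the pair $(\Xss,D)$ is log canonical of depth $2n+t$, where $t$ is the number of triangles. The depth is attained on every Zariski neighbourhood of some point with finite stabiliser.
\end{thm}

\begin{proof}
Lift the points $x_v$ to non-zero isotropic vectors, which changes nothing in the statement. Consider the map which records the $x_v$ for $v\in\Theta$ and the values $q_e$ for $e\in E'$. It is smooth outside $\Sigma$: by moving an end of $e$ in $V'$, we can vary $q_e$ and nothing else. Thus outside $\Sigma$, the pair is a smooth pull-back of a product. The factors are the pairs of Lemma \ref{cycle}, one for each cycle of $\Theta$, and $\mathbb A^{E'}$ with its coordinate hyperplanes. This product is log canonical of depth $|E|+t=2n+t$. By Proposition \ref{offsigma}, $(\Xss,D)$ is log canonical of depth at most $2n+t$.

Let $W\subset\Xss$ be the set where all $q_e$ vanish and each triangle lies in $W_3$. By Lemma \ref{cycle}, the depth $2n+t$ is attained near every point of $W\backslash\Sigma$. Such points have finite stabiliser, by Lemma \ref{stab} applied to the stars of two adjacent vertices of $V'$. If $W$ is non-empty, it is an intersection of lc centres. It is then a union of lc centres by (B1), and so is not contained in $\Sigma$. It remains to find a point of $W$.

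A graph of maximum degree $4$ has a $2$-colouring of its vertices whose monochromatic components have at most $6$ vertices \cite{HST}. Recolour each triangle with the first colour. Since the triangles are far apart, the components now have at most $39$ vertices. As $\Gamma$ is connected, each colour occurs $\gtrsim n$ times. Send the components of the first colour to distinct points of the conic $Q\cap\PP(\C^3\oplus0)$, and those of the second to distinct points of $Q\cap\PP(0\oplus\C^3)$. Then all $q_e$ vanish, and each triangle goes to a single point.

List each colour class component by component, and let $\rho$ shift each list cyclically by $39$ places. Distinct points of a smooth conic have non-zero product. So the invariant $\prod_vx_v\cdot x_{\rho(v)}$ does not vanish, and our point is semistable.
\end{proof}

\section{The weight of a typical graph}\label{sectMain}

\subsection{The Hodge type}
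\begin{thm}\label{main}
For almost all $4$-regular graphs $\Gamma$ on $\ell+2$ vertices, and every decompletion $G=\Gamma\backslash v$,
\[
0\neq I_G^\mm\in\Per^{\,2\ell-3,\ t+8}\ ,
\]
where $t$ is the number of triangles in $\Gamma$.
\end{thm}

\begin{proof}
By Theorem \ref{dichotomy}, we must show that $\overline\omega$ is logarithmic on $Y$, of depth $2n+t=2\ell+4+t$.

Let $v$ be a valuation of $\C(Y)$. Extend it to an algebraic closure, with valuation ring $\OO_v$. At most five of $n$ general points lie in a hyperplane. So for $n>10$ the generic orbit is stable by the Hilbert--Mumford criterion, and is closed in $\Xss$. The quotient $\Xss/\!/\SO_6$ is projective, and the quotient map takes closed invariant sets to closed sets after any base change \cite{GIT}. Hence the closure of the generic orbit in $\Xss$ over $\OO_v$ has a non-empty special fibre. It is flat and of finite type over a valuation ring with algebraically closed fraction field, so it has an $\OO_v$-point $x$. This is defined over a finite extension $K$ of $\C(Y)$.

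The map $g\mapsto gx$ makes $K(\SO_6)$ a finite extension of $\C(X)$, and pulls $\omega$ back to the product of $\overline\omega$ and a Haar form. Extend $v$ to $K(\SO_6)$ by the Gauss valuation, which is centred at the generic point of the special fibre of $\SO_6$. This changes neither its rank nor its log discrepancy, and the extension has a centre on $\Xss$. By Theorem \ref{lc}, $\overline\omega$ is logarithmic of depth at most $2n+t$.

Conversely, take the point with finite stabiliser from Theorem \ref{lc}, and a smooth subvariety $S$ through it, of dimension $d$, transverse to its orbit. After shrinking $S$, the map $\SO_6\times S\to\Xss$ is \'etale. Again $\omega$ pulls back to the product of a Haar form and $\overline\omega$. So the pull-back of $\overline\omega$ to $S$ has depth $2n+t$. Since $\C(S)$ is finite over $\C(Y)$, the depth on $Y$ is at least $2n+t$.
\end{proof}

\begin{cor}\label{nontate}
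For almost all primitive $\phi^4$ graphs $G$, any mixed Hodge structure which has $I^\mm_G$ as a period has a Hodge type with $p-q=2\ell-11-t$. In particular $I_G^\mm$ is not a period of a mixed Tate motive over any number field.
\end{cor}

\begin{proof}
If $h^{p,q}(\mathsf H)=0$, then no period of $\mathsf H$ has a component of type $(p,q)$. The number $t$ is bounded in probability.
\end{proof}

\begin{remark}
Assume the period conjecture, so that motivic periods of varieties over $\Q$ are determined by their values. Then for almost all $G$, the number $I_G$ is not a $\overline\Q$-linear combination of multiple zeta values, or of multiple polylogarithms at algebraic points. Nor is it a sum of integrals with fewer than $2\ell-3$ integrations, since these have $p<2\ell-3$. So the upper bound of \cite{BY} on the number of integrations is then attained for almost all graphs.
\end{remark}

\subsection{Sums of graphs}
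The primitive graphs with $\ell$ loops contribute to the beta function with positive rational coefficients, up to a common factor. One might hope that the non-Tate periods cancel in this sum. They do not.

\begin{cor}\label{nocancel}
For all sufficiently large $\ell$, any sum $\sum_Gw_GI_G^\mm$ over all primitive $\phi^4$ graphs with $\ell$ loops, with coefficients $w_G>0$, has a non-zero component of type $(2\ell-3,8)$. In particular it is not mixed Tate.
\end{cor}

\begin{proof}
Theorem \ref{dichotomy} holds for every graph. It shows that the component of $I_G^\mm$ of this type is either $0$ or all of $I_G^\mm$. A positive proportion of the graphs $\Gamma$ have no triangles, so the second case occurs by Theorem \ref{main}. The period of this component of the sum is therefore positive.
\end{proof}

\subsection{Galois conjugates}
Panzer and Schnetz \cite[Conjecture 1.3]{PS} proposed two statements. In their Scenario 1, the span of the motivic $\phi^4$ periods is stable under the Galois group. In Scenario 2, the Galois conjugates of an $\ell$-loop $\phi^4$ period are obtained from it by adding periods of primitive graphs, of arbitrary vertex degrees, with fewer loops. They mention periods which are not polylogarithmic as a possible source of counterexamples. In what follows the Galois group is the full one, including its reductive part.

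\begin{cor}\label{coaction}
For almost all $G$, the period $I_G^\mm$ has a Galois conjugate outside the space spanned by the motivic periods of all primitive $\phi^4$ graphs with $\ell$ loops and of all primitive graphs with fewer loops. Hence Scenario 2 is false.
\end{cor}

\begin{proof}
The conjugates of $I_G^\mm$ span the de Rham realisation of a mixed Hodge structure \cite{Brnotes}. By Theorem \ref{main} and Hodge symmetry, their complex span contains a non-zero element of type $(t+8,2\ell-3)$. We may assume that $t+8<2\ell-3$. By Theorem \ref{dichotomy}, no $\phi^4$ graph with $\ell$ loops has a component of this type.

Now take a primitive graph with $\ell'<\ell$ loops, and a good model of its parametric integral, of dimension $2\ell'-1$. A section of $K_Y+P$ gives a top form on $\PP^{2\ell'-1}$ with at most a simple pole along a hypersurface of degree $\ell'$, and so vanishes. Hence all Hodge types of this graph have $p,q\leq2\ell'-2<2\ell-3$.
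\end{proof}

\begin{remark}
We have not decided Scenario 1. The proof of Corollary \ref{coaction}, with $t=0$, shows that it would force $\phi^4$ graphs of arbitrarily high loop order to have components with $p=8$. To disprove it, it would therefore suffice to show that $I_G^\mm$ lies in $F^9$ for all but finitely many primitive $\phi^4$ graphs.
\end{remark}

\begin{remark}
Our proof does not exhibit an explicit graph of the generic type. Apart from expansion and sparseness, randomness is used only in Lemma \ref{count}. Does Theorem \ref{main} hold for every large non-bipartite Ramanujan graph of large girth?
\end{remark}

\end{document}
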